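\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\tw}{\widetilde{w}}
\newcommand{\Hess}{\operatorname{Hess}}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\noindent\textit{#1.}}{\hfill$\Box$\par\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\large\textbf{Smooth Local Solvability of Degenerate Monge-Amp\`ere Equations, and Counterexamples of Finite Order}}

\bigskip
{\small
\noindent\textbf{Abstract.} We study the local problems of prescribed Gaussian curvature and of isometric embedding into $\R^3$, at a point where the curvature $K$ and its gradient vanish. Both are shown to have $C^\infty$ solutions if $K$ is a nonvanishing smooth multiple of a function which is analytic in some smooth coordinates. This covers every critical point of finite Milnor number, hence all curvatures outside a set of infinite codimension. For a general Monge-Amp\`ere equation with smooth data we obtain $C^\infty$ solutions whenever the Hessian of $K$ is positive definite or has a negative eigenvalue, the hypothesis under which Khuri obtained finite differentiability. This condition on the Hessian is sharp: both problems have counterexamples in which $K$ vanishes to exactly second order.

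\medskip
\noindent\textit{Mathematics Subject Classification} (2020): 53A05, 35J96, 35M10\par}

\section{Introduction}

Is a given smooth function $K(x_1,x_2)$ the Gaussian curvature of a graph over some neighborhood of the origin? The question is whether
\begin{equation}\label{graph}
z_{11}z_{22}-z_{12}^2=K(1+|\nabla z|^2)^2
\end{equation}
has a local solution. Throughout the paper, smooth means $C^\infty$.

Smooth solutions exist classically if $K(0)\neq0$. C.-S. Lin treated the cases $K\geq0$ and $\nabla K(0)\ne0$ in [13], [14]; for smooth solutions see Hong and Zuily [8] and Nakamura and Maeda [17]. Han, Hong and Lin [5] studied nonpositive curvature. When $K$ changes sign there are results for zero sets consisting of one curve [3], [10], two transversal curves [6], or two tangent curves [15], and under a condition on a directional derivative of $K$ [12]. Our starting point is Khuri's paper [9], on critical points where the Hessian is nondegenerate or has a negative eigenvalue. It produces $C^{l-98}$ solutions from $C^l$ data, on a neighborhood depending on $l$. Han and Khuri [7] later found smooth solutions when the equation changes type to finite order across two smooth transversal curves.

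Call $K$ of \textit{analytic type} if, in some smooth coordinates centered at the origin, it is the product of a real analytic function and a nonvanishing smooth function. The zero set may then have any number of branches, with arbitrary multiplicities, cusps and tangencies. If the Milnor number $\dim\R[[x_1,x_2]]/(\p_1K,\p_2K)$ is finite, a theorem of Tougeron (see [1, \S6]) says that a smooth change of coordinates turns $K$ into a polynomial, so $K$ is of analytic type. The germs of infinite Milnor number form a set of infinite codimension.

\begin{stmt}{Theorem 1.1}
Let $K$ be smooth, with $K(0)=|\nabla K(0)|=0$. If $K$ is of analytic type, or if $\Hess K(0)$ has a negative eigenvalue, then \eqref{graph} has a $C^\infty$ solution near the origin.
\end{stmt}

The local isometric embedding of a metric $h$ with curvature $K$ leads to the Darboux equation
\begin{equation}\label{darboux}
\det(z_{ij}-\Gamma_{ij}^kz_k)=K\det h\,(1-|\nabla z|_h^2).
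\end{equation}
Each component of an isometric immersion into $\R^3$ satisfies it. Conversely, for a solution with $|\nabla z|_h<1$ the metric $h-dz^2$ is flat, and this yields an embedding (see [4]).

\begin{stmt}{Theorem 1.2}
A smooth metric whose curvature satisfies the hypotheses of Theorem 1.1 has a $C^\infty$ local isometric embedding into $\R^3$. In particular this holds when the curvature vanishes at a critical point of finite Milnor number.
\end{stmt}

The metric itself need not be analytic in any coordinates. As in [9], we regard both problems as cases of
\begin{equation}\label{MA}
\Phi(z):=\det H-Kf(x_1,x_2,z,\nabla z)=0,\qquad H_{ij}=z_{ij}+a_{ij}(x_1,x_2,z,\nabla z).
\end{equation}
Here $f>0$ and $a_{ij}=a_{ji}$ are smooth near $0\in\R^5$, and the $a_{ij}$ vanish at $0$ together with their first derivatives. We call \eqref{MA} \textit{geometric} if $H$ is the covariant Hessian of $z$ for a metric $h$ whose curvature $K_h$ is a smooth multiple of $K$. Equations with $a_{ij}=0$ are geometric, and so is \eqref{darboux}, written in coordinates with $\Gamma_{ij}^k(0)=0$. Thus the next result contains the previous two.

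\begin{stmt}{Theorem 1.3}
Let $K$ be smooth, with $K(0)=|\nabla K(0)|=0$. Equation \eqref{MA} has a $C^\infty$ local solution, with $z(0)$ and $\nabla z(0)$ arbitrarily small, in each of the following cases:

$i)$ $\Hess K(0)$ is positive definite;

$ii)$ $\Hess K(0)$ has a negative eigenvalue;

$iii)$ the equation is geometric and $K$ is of analytic type.
\end{stmt}

Some hypothesis on $K$ is necessary. Khuri [11] found unsolvable Monge-Amp\`ere equations of a related form, and a recent preprint of OpenAI [18] constructs a smooth metric with no smooth local isometric immersion into $\R^3$. (An earlier example was announced in [16]; its status is discussed in [18].) In [11] and [18] the degeneracy is of infinite order. It was conjectured in [9] that solutions exist whenever $K$ vanishes to finite order and the $a_{ij}$ vanish to higher order. It was also remarked there, without proof, that one positive eigenvalue of $\Hess K(0)$ suffices. For sufficiently smooth solutions both assertions fail.

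\begin{stmt}{Theorem 1.4}
There is an absolute integer $N_0$ with the following property. Let $K$ be smooth, and suppose that $K=|\nabla K|=0$ and $\Hess K\geq0$ at a sequence of points $p_j\to0$, $p_j\neq0$.

$a)$ For every smooth $f>0$ on $\R^5$ there is a smooth $\widetilde K$, with the same Taylor series at $0$ as $K$, such that $\det(z_{ij})=\widetilde Kf$ has no $C^{N_0}$ solution near $0$.

$b)$ If $K$ is the curvature of a smooth metric $h$, then some smooth metric with the same Taylor series at $0$ as $h$ has no $C^{N_0}$ isometric immersion into $\R^3$ near $0$.
\end{stmt}

This applies to $K=x_2^2$ and to every degenerate nonnegative quadratic form. Each of these is the curvature of a metric, by the Cauchy-Kovalevskaya theorem. Together with Theorem 1.3 we obtain

\begin{stmt}{Corollary 1.1}
Let $q$ be a quadratic form. Either geometric problem is smoothly solvable for all smooth data with $K=q+O(|x_1|^3+|x_2|^3)$ if and only if $q$ is positive definite or has a negative eigenvalue.
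\end{stmt}

\noindent\textbf{Remark.} 1) The mechanism behind Theorem 1.4 is that of [18]: regularity enters a bounded region of negative curvature from two opposite ends, and this is incompatible with a suitable perturbation in the middle. New here are the finite order of vanishing, the exclusion of $C^{N_0}$ solutions, and the case of prescribed curvature.

2) Unlike [9], we consider only smooth data. We do not compute $N_0$, and we do not know whether the examples admit $C^2$ solutions.

\medskip
The linearization of \eqref{MA} has principal part $\p_y^2+\p_xk\p_x$, with $k$ a positive multiple of $K$. Estimates of order $s$ produce a term $sk_x\p_x$, and if this is treated as a small error the domain shrinks with $s$. We use its sign instead. In case $(iii)$ the key point is Lemma 3.3, which reflects the fact that the branches of an analytic curve move apart as they leave the origin.

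We make some normalizations for Theorem 1.3. In case $(ii)$, rotate so that $\p_2^2K(0)<0$. A geometric equation keeps its form under changes of coordinates, and a quadratic change restores $\Gamma^k_{ij}(0)=0$. So in case $(iii)$ we may absorb a positive factor into $f$ and take $K$ analytic. If $K\equiv0$ then $z=0$ is a solution. Otherwise $K$ has finite order $m\geq2$, and we rotate so that $\p_2^mK(0)\neq0$. In the other two cases put $m=2$. Solving \eqref{MA} for $z_{22}$ gives a formal power series solution with Cauchy data $z=x_1^2/2$, $z_2=0$ on $x_2=0$. By Borel's lemma it is the Taylor series of a smooth function $z_0$. Then $\Phi(z_0)$ vanishes to infinite order at $0$, and for $z_0$ we have $H_{11}(0)=1$, $H_{12}(0)=0$.

In \S2 we put the linearized equation in normal form, and in \S3 we prove the basic estimate. Linear existence and the Moser estimate follow in \S4. The iteration is carried out in \S5, and Theorem 1.4 is proved in \S6.

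\section{The Linearized Equation}

The reduction below is of the kind used in [14], [9] and [10]. Let $z\in C^n$, $n\geq6$, with $H_{11}\neq0$, and set
\[
\mu=H_{12}/H_{11},\qquad \kappa=Kf/H_{11}^2,\qquad Y=\p_2-\mu\p_1 .
\]
Define coordinates $(x,y)$ by $y=x_2$, $Yx=0$, and $x=x_1$ on $x_2=0$. Put $\Omega=\sqrt{\det h}$ if the equation is geometric and $\Omega=1$ otherwise, and let
\begin{equation}\label{Lz}
\mathcal L_zw=\Phi'(z)w-\Omega\,\p_1\big(\Omega^{-1}H_{11}^{-1}\Phi(z)\p_1w\big).
\end{equation}

\begin{stmt}{Lemma 2.1}
There is a function $E>0$ such that $(EH_{11})^{-1}\mathcal L_z(Ew)=Lw$, where
\begin{equation}\label{L}
L=P+b\p_x+c,\qquad P=\p_y^2+\p_xk\p_x,\qquad k=(\p_1x)^2\kappa .
\end{equation}
The coordinates, $E$ and the coefficients are of class $C^{n-5}$. For a geometric equation $b=\tilde bk$ with $\tilde b\in C^{n-5}$. For any equation, $b(0)=0$ when $z=z_0$.
\end{stmt}

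\begin{pf}
Let $C^{ij}$ be the cofactor matrix of $H$, and write
\[
\Phi'(z)w=\Omega\,\p_i(\Omega^{-1}C^{ij}\p_jw)+W\cdot\nabla w+W_0w .
\]
In the geometric case the tensor $\Omega^{-2}C^{ij}=(\Delta_hz)h^{ij}-\nabla^i\nabla^jz$ has divergence $-K_h\nabla^jz$, so $W$ is a multiple of $K$. Otherwise, since the cofactor matrix of $(z_{ij})$ is divergence free, each term of $W$ contains $K$ or a first derivative of some $a_{ij}$. Hence $W(0)=0$ for $z=z_0$. Next,
\[
C=H_{11}\,Y\otimes Y+H_{11}^{-1}\det H\ \p_1\otimes\p_1,
\]
and \eqref{Lz} replaces $\det H$ by $Kf$. As $Y=\p_y$ and $\p_1=(\p_1x)\p_x$, we get $H_{11}^{-1}\mathcal L_z=P+b_1\p_x+b_2\p_y+c_1$, where $b_1-H_{11}^{-1}W\cdot\nabla x$ is a multiple of $k$. Conjugation by $E=\exp(-\frac12\int_0^yb_2)$ removes $b_2$ and adds $2kE_x/E$ to $b_1$.
\end{pf}

The adjoint $L^*$ has the same form, with $-b$ in place of $b$. We work in a square $X=\{|x|,|y|<r\}$, and all coefficients and weights are tacitly cut off outside a neighborhood of $\overline X$. Let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\R^2)$, let $\|\cdot\|_j$ be the norm of $H^j(\R^2)$, and let $\|w\|_{(j)}=\|(1-\p_x^2)^{j/2}w\|$ be the norm of $H^{(j)}$. Fix an even function $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

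A \textit{multiplier of order} $n$ is a Fourier multiplier in $x$ whose symbol satisfies $|R^{(j)}(\xi)|\le C_j\langle\xi\rangle^{n-j}$. We use the symbol calculus for products of multipliers and functions. We also use pseudolocality: a multiplier placed between cutoffs in $x$ with disjoint supports is smoothing in $x$. The calculus is needed only to a fixed order, so its remainders involve at most $l_0$ derivatives of $k,b,c$, where $l_0\geq10$ is an absolute integer.

For even integers $0\le\sigma\le s$ and $\theta\geq1$ put
\[
p(\p_x)=(1-\p_x^2)^{\sigma/2}(1-\theta^{-2}\p_x^2)^{(s-\sigma)/2},\qquad S=p(\p_x)^{-1},\qquad T=\p_x(\theta^2-\p_x^2)^{-1/2}.
\]
Then $T$ has norm at most one and is a multiplier of order $0$, uniformly in $\theta$. Assume that
\begin{equation}\label{coef}
|k|_{C^{l_0+j}}+|b|_{C^{l_0+j}}+|c|_{C^{l_0+j}}\le C\theta^{(j-\sigma)_+},\qquad 0\le j\le s .
\end{equation}
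Constants below are independent of $\theta$.

\begin{stmt}{Lemma 2.2}
The operator $\hL=SLS^{-1}$ has the form
\[
\hL=P+b\p_x-\big(\sigma+(s-\sigma)T^*T\big)k_x\p_x+Z .
\]
Here $Z$ is the sum of an operator bounded from $L^2$ to $H^{(1)}$ and finitely many terms $R\circ a$, where $R$ is a multiplier of order $0$ with real symbol and $a$ is a derivative of $k$, $b$ or $c$ of order at most two.
\end{stmt}

\begin{pf}
Write $L=\p_y^2+\p_x^2\circ k+\p_x\circ(b-k_x)+c-b_x$, and apply to each coefficient the Leibniz formula
\begin{equation}\label{leib}
SaS^{-1}=\sum_{j=0}^s\frac{(-1)^j}{j!}\frac{p^{(j)}}{p}(\p_x)\circ\p_x^ja .
\end{equation}
The terms with $j=0$ give $L$. The only other term of positive order is $-\Sigma\p_x\circ k_x$, where $\Sigma=\p_x(p'/p)(\p_x)$ differs from $\sigma+(s-\sigma)T^*T$ by a multiplier of order $-2$. The terms of order zero involve $\Sigma$ and $\p_x^2(p''/p)(\p_x)$, which have real symbols. The remaining terms have negative order. They are uniformly bounded from $L^2$ to $H^{(1)}$ by \eqref{coef}, since for $j\geq3$ the symbol of $p^{(j)}/p$ is $O(\langle\xi\rangle^{-3}\theta^{-(j-\sigma-3)_+})$.
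\end{pf}

\begin{stmt}{Lemma 2.3}
Let $w\in C_c^\infty(X)$ be supported in a fixed strip $|x|\le r'<r$. Let $\tw=\psi Tw$, where $\psi(x)\in C_c^\infty(-r,r)$ equals $1$ near $[-r',r']$. For smooth $\alpha(x)$, $a(x,y)$ and Lipschitz $B(x,y)$,
\begin{align}
(\hL w,\alpha w_x-\tfrac12\alpha'w)&=\int\alpha'w_y^2+\alpha\big(b-(\sigma-\tfrac12)k_x\big)w_x^2-(s-\sigma)\alpha k_x\tw_x^2+O(\|w\|^2),\label{A}\\
-(\hL w,aw)&=\int a(w_y^2+kw_x^2)+O(\|w\|^2),\label{B}\\
\int Bw_yPw&=\int-\tfrac12B_yw_y^2+\tfrac12(Bk)_yw_x^2-B_xkw_xw_y,\label{C}\\
\|aPw\|&\le\|abw_x\|+s\|ak_xw_x\|+\|a\hL w\|+O(\|w\|).\label{D}
\end{align}
The implied constants involve only a fixed number of derivatives of $\alpha$ and $a$.
\end{stmt}

\begin{pf}
Integration by parts gives \eqref{C}, gives \eqref{B} for $P$, and gives
\[
(Pw,\alpha w_x-\tfrac12\alpha'w)=\int\alpha'w_y^2+\tfrac12\alpha k_xw_x^2+O(\|w\|^2).
\]
An operator of order one in $x$ with imaginary principal symbol has quadratic form $O(\|w\|^2)$. This disposes of $Z$, and of the first order terms when they are paired with a multiple of $w$. The operator $T^*\alpha k_xT$ and the symmetric part of $\alpha T^*Tk_x$ have the same principal symbol, and neither Weyl symbol has a term of order $-1$. Their difference therefore has order $-2$. With pseudolocality this proves \eqref{A}. Finally, commuting $a$ with a multiplier $R$ of order $0$ gives
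\begin{equation}\label{comm}
\|aRu\|\le\|R\|\,\|au\|+C_a\|u\|_{(-1)},
\end{equation}
and \eqref{D} follows.
\end{pf}

\section{The Basic Estimate}

In \S\S3--5 we take $z=z_0+\zeta$, where $\zeta\in H^\infty(\R^2)$ and $\|\zeta\|_l\le\e_1$, with $l=l_0+15$. On a small fixed neighborhood of the origin, the map $(x_1,x_2)\mapsto(x,y)$ is $C^1$ close to the identity and bounded in $C^2$, and it fixes $0$. All constructions below are uniform in $\zeta$.

\begin{stmt}{Theorem 3.1 (Basic Estimate)}
Assume one of the cases of Theorem 1.3 and fix $A\geq4$. There are $r,\e_1>0$ such that, whenever $2\le\sigma\le s\le A\sigma$ and \eqref{coef} holds, every $w$ as in Lemma 2.3 satisfies
\[
\|w_y\|+\|w\|_{(1/(m+2))}\le C\N,\qquad \N:=\|\hL w\|_{(1)}+\|w\| .
\]
The constant depends on $s$, $r'$ and the constant in \eqref{coef}. The same holds with $L^*$ in place of $L$.
\end{stmt}

It suffices to prove
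\begin{equation}\label{goal}
\int w_y^2+d^mw_x^2\le C\N^2,
\end{equation}
where $d(x,y)$ is the vertical distance to a finite union of Lipschitz graphs. Indeed, let $u=w(x+\eta,y)-w(x,y)$ and $t=|\eta|^{2/(m+2)}$, with $\eta$ small. Poincar\'e's inequality in $y$ and \eqref{goal} give
\[
\|u\|^2\le Ct^2\|u_y\|^2+C\int_{d>t}u^2\le C(t^2+\eta^2t^{-m})\N^2\le C|\eta|^{4/(m+2)}\N^2,
\]
which bounds $\|w\|_{(1/(m+2))}$. Note also that the left sides of \eqref{A} and \eqref{B} are $O(\N^2)$.

\medskip
\begin{pf}[Proof in cases $(i)$ and $(ii)$]
In case $(i)$, $k$ is at least a positive multiple of $y^2$, and \eqref{B} with $a=1$ gives \eqref{goal}.

In case $(ii)$, $k_y$ vanishes on a graph $y=\gamma(x)$. With $t=y-\gamma(x)$ we have $-tk_y\geq c_0t^2$ for some $c_0>0$. Let $\e_0$ be small in terms of $A$, $c_0$ and $\sup|\gamma'|$. Choose $r$ and $\e_1$ so that $|b|,|k|\le\e_0$ in $X$. Put
\[
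F=\int w_y^2+t^2w_x^2,\qquad q(x)=\sigma k_x(x,\gamma(x)),\qquad \alpha=-q\,\big(1-\chi(q/4\e_0)\big).
\]
Since $\sigma k_x=q+O(t)$, and $|q|\geq4\e_0$ where $\alpha\neq0$, we have
\[
\alpha\big(b-(\sigma-\tfrac12)k_x\big)\geq\tfrac14\alpha^2-Ct^2,\qquad -\alpha k_x\geq-Ct^2 .
\]
Thus \eqref{A} and \eqref{comm} yield
\begin{equation}\label{step1}
\|\alpha w_x\|^2\le C(F+\N^2).
\end{equation}

Next we use a weighted form of the multiplier $k_y\p_y$ from [9, Lemma 2.3]. Let
\[
B=-\tau^{-1}\sinh\tau t,\qquad\omega=\cosh\tau t,\qquad F_\tau=\int\omega w_y^2+|Bt|w_x^2\geq F .
\]
By \eqref{C}, and \eqref{B} with $a=\omega$,
\[
\int\omega w_y^2+\tfrac12Bk_yw_x^2\le\int Bw_yPw+\int\gamma'\omega kw_xw_y+C_\tau\N^2 .
\]
Taking $a=\omega k$ in \eqref{B} gives $\int\omega k^2w_x^2\le\e_0\int\omega w_y^2+C_\tau\N^2$, so the term containing $\gamma'$ can be absorbed. With $\phi=B\omega^{-1/2}$ we obtain
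\[
F_\tau\le C_0\|\phi Pw\|^2+C_\tau\N^2,
\]
where $C_0$ depends only on $c_0$. Because $s\le A\sigma$, we have $|b|+s|k_x|\le9A\e_0+C(|\alpha|+|t|)$. Hence by \eqref{D},
\[
\|\phi Pw\|\le9A\e_0\|\phi w_x\|+C\|\phi(|\alpha|+|t|)w_x\|+C_\tau\N ,
\]
with $C$ independent of $\tau$. Now $\phi^2\le|Bt|\min(1,|\tau t|^{-1})$, so the first term is absorbed by the choice of $\e_0$. Split the square of the second term at $|\tau t|=\Lambda$. The outer part is at most $C\Lambda^{-1}F_\tau$. By \eqref{step1} the inner part is at most $C_\Lambda\tau^{-2}(F+\N^2)$. Choosing first $\Lambda$ and then $\tau$ large gives $F\le C\N^2$.
\end{pf}

The rest of this section concerns case $(iii)$. Until the end of Lemma 3.3, constants do not depend on $s$.

By the theorems of Weierstrass and Puiseux, $K$ is a unit times $\prod_{j=1}^m(x_2-r_j(x_1))$, where on each side of $x_1=0$ the $r_j$ are convergent series in a fractional power of $|x_1|$. The quotients $r_j/x_1$ tend to the roots of the leading form of $K$, which are the same on both sides. We may therefore label the roots so that $r_j\in C^{1,\iota}$ and $|r_j''|\le C|x_1|^{\iota-1}$, for some $\iota\in(0,1)$. Let $\phi_0=0$, let $\phi_{2j-1},\phi_{2j}=\operatorname{Re}r_j\pm\operatorname{Im}r_j$, and put $\ell_i=x_2-\phi_i(x_1)$. Then
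\begin{equation}\label{factor}
|k|=U\prod_{j=1}^m\rho_j,\qquad \rho_j=(\ell_{2j-1}^2+\ell_{2j}^2)^{1/2},\qquad \log U\ \text{bounded and Lipschitz}.
\end{equation}
In the coordinates $(x,y)$ we have $\p_y\ell_i\approx1$. So $\ell_i$ vanishes on a $C^{1,\iota}$ graph $y=\gamma_i(x)$ through the origin, and $|\ell_i|\approx|y-\gamma_i|$. Let $d=\min_i|y-\gamma_i|$. Fix $C_1\geq\max|\gamma_i'|+2$. In the cone $|y|\le C_1|x|$ we may assume $x_1/x\approx1$. Then $|\nabla^2\ell_i|\le C|x|^{\iota-1}$ in this cone, and $|\gamma_i''|\le C|x|^{\iota-1}$.

On the side $x>0$, either $\gamma_i\equiv\gamma_j$, in which case we put $q_{ij}=\infty$, or there is $q_{ij}\geq1$ such that
\begin{equation}\label{gap}
|\gamma_i-\gamma_j|\approx x^{q_{ij}},\qquad \frac{x(\gamma_i-\gamma_j)'}{\gamma_i-\gamma_j}\to q_{ij}\quad\text{as }x\to0 .
\end{equation}
To see this, evaluate $\ell_j$ on $y=\gamma_i(x)$:
\[
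(\phi_i-\phi_j)(x_1)=(\gamma_i-\gamma_j)\int_0^1\p_y\ell_j\big(x,\gamma_j+t(\gamma_i-\gamma_j)\big)\,dt .
\]
The left side is a Puiseux series in $x_1$, and along this curve $x_1$ is a $C^{1,\iota}$ function of $x$ with positive derivative. The integral is $\approx1$ and has derivative $O(x^{\iota-1})$. This gives \eqref{gap}. The side $x<0$ is treated in the same way, with its own exponents.

When $1/\e$ is a positive integer, define
\[
\lambda(t)=\e\sum_{j=1}^{1/\e}\chi(2^{-j}t).
\]
This function has compact support, equals $1$ on $[-1,1]$, and satisfies $|\lambda'|\le C\e/(1+|t|)$.

\begin{stmt}{Lemma 3.1}
In a fixed neighborhood of the origin $|k_x|\le C(|k_y|+|k|^{1/2})$. For each $\e$ there are $\delta>0$ and a Lipschitz function $\beta$ on that neighborhood such that
\begin{equation}\label{crude}
|\beta|\le C_\e|x|,\qquad|\nabla\beta|\le C_\e,\qquad|xk_x+\beta k_y|\le C_\e|k|,
\end{equation}
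and such that for $|x|<\delta$
\begin{equation}\label{fine}
\beta_y\geq-C\e,\qquad|xk_x+(\beta k)_y-\nu k|\le C\e|k| .
\end{equation}
On each side of $x=0$, $\nu$ is a finite sum $\sum c_{in}\lambda((y-\gamma_i)/|x|^{q_n})$, whose constants $c_{in}\geq0$ and $q_n\geq1$ are independent of $\e$.
\end{stmt}

\begin{pf}
Let $x>0$ and $V=x\p_x+\beta\p_y$. The function $\p_x\ell_i+\gamma_i'\p_y\ell_i$ vanishes on $y=\gamma_i$, and is $O(x^{\iota-1}|y-\gamma_i|)$. For $|y-\gamma_i|\le x$ this follows from the bound on $\nabla^2\ell_i$, and elsewhere from H\"older continuity. Hence
\begin{equation}\label{Vl}
V\ell_i=(\beta-x\gamma_i')\p_y\ell_i+O(x^\iota|\ell_i|).
\end{equation}
Given functions $e_i(x)$ with $|e_i-e_j|\le\Lambda|\gamma_i-\gamma_j|$, the function
\begin{equation}\label{interp}
\min_i\big(e_i+\Lambda\min(|y-\gamma_i|,2C_1x)\big)
\end{equation}
equals $e_i$ on $y=\gamma_i$ and is $\Lambda$-Lipschitz in $y$. By \eqref{gap} we may take $e_i=x\gamma_i'$ and a fixed $\Lambda$. By \eqref{Vl} and \eqref{factor}, the resulting function $\overline\beta$ satisfies \eqref{crude} with fixed constants. Thus $|k_x|\le C(|k_y|+|k|/x)$. In the cone we have $|k|\le Cx^2$. Outside it $|k|\approx|y|^m$ and $|k_x|\le C|y|^{m-1}$. This proves the first assertion.

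Let $1=q_1<q_2<\cdots$ list the number $1$ and the finite $q_{ij}$. Put $q_0=0$ and
\[
G(t)=\sum_n(q_n-q_{n-1})\lambda(t/x^{q_n}),\qquad \beta_0(x,y)=\int_0^yG(d(x,y'))\,dy' .
\]
Then $0\le G\le C$, and $G(t)=0$ for $|t|\geq C_\e x$. For small $x$ we have $G(x^{q_n})=q_n$. Also
\begin{equation}\label{slow}
|G(t)-G(t')|\le C\e\,\big|\log|t/t'|\big| .
\end{equation}
Since $|x\p_xG|\le C$ and $G$ has bounded variation in $t$, we get $|\beta_0|\le C_\e x$ and $|\nabla\beta_0|\le C_\e$. On the segment from $\gamma_i$ to $y$, the function $\log(|y-\gamma_i|/d(x,\cdot))$ is nonnegative and has bounded mean. So \eqref{slow} gives
\[
\beta_0(x,y)-\beta_0(x,\gamma_i)=(y-\gamma_i)\big(G(y-\gamma_i)+O(\e)\big).
\]
Take $y=\gamma_j$ and compare with \eqref{gap}. For small $x$, the functions $e_i=x\gamma_i'-\beta_0(x,\gamma_i)$ then satisfy $|e_i-e_j|\le C\e|\gamma_i-\gamma_j|$. Let $\beta$ be the sum of $\beta_0$ and the corresponding function \eqref{interp}. We obtain
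\[
\beta_y=G(d)+O(\e),\qquad \beta-x\gamma_i'=(y-\gamma_i)\big(G(y-\gamma_i)+O(\e)\big).
\]
Now $(y-\gamma_i)\p_y\ell_i/\ell_i=1+O(|y-\gamma_i|^\iota)$, and $G(y-\gamma_i)=0$ unless $|y-\gamma_i|\le C_\e x$. So for small $x$, \eqref{Vl} becomes $V\ell_i=(G(y-\gamma_i)+O(\e))\ell_i$. Also $V\log U=O(\e)$ for small $x$.

Let $i,i'$ be the two indices occurring in $\rho_j$, and let $t\geq t'$ be the distances from $y$ to the two graphs, in decreasing order. Up to $O(\e)$, $V\log\rho_j$ is a convex combination of $G(t)$ and $G(t')$ in which $G(t')$ has weight $O((t'/t)^2)$. By \eqref{slow},
\[
V\log\rho_j=G(t)+O(\e)=\sum_{q_n\le q_{ii'}}(q_n-q_{n-1})\lambda\big((y-\gamma_i)/x^{q_n}\big)+O(\e).
\]
The last step uses $|\lambda'|\le C\e$ for $q_n\le q_{ii'}$, and $t/x^{q_n}\to\infty$ for $q_n>q_{ii'}$. For the same reasons,
\[
\lambda(d/x^{q_n})=\sum_i\lambda\big((y-\gamma_i)/x^{q_n}\big)+O(\e),
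\]
where $i$ runs over one representative of each class of the equivalence relation $q_{ij}\geq q_n$. Thus $V\log|k|+\beta_y=\nu+O(\e)$, with $\nu$ of the stated form, and \eqref{fine} follows. Finally, patch $\beta$ with $\overline\beta$ by a partition of unity in $x$.
\end{pf}

Put $e(w)=w_y^2+|k|w_x^2$ and $\mathcal R(w)=(\|Pw\|+\|kw_x\|)\|w\|$. We would like to take $a=\operatorname{sgn}k$ and $a=\nu$ in \eqref{B}, but neither is smooth. The remedy is to subtract a local mean from $w$. The first test function below was suggested by Beals' construction for indefinite Sturm-Liouville problems [2].

\begin{stmt}{Lemma 3.2}
Let $r$ be small, $w\in C_c^\infty(X)$, and let $\omega(x)\geq0$ be smooth. Then
\begin{equation}\label{energy}
\int\omega e(w)\le C\int\omega w_y^2+C_\omega\mathcal R(w).
\end{equation}
If $\omega$ is supported in $|x|\le\delta$, with $\delta=\delta(\e)$ small, then
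\begin{equation}\label{equi}
\Big|\int\omega\nu(w_y^2+kw_x^2)\Big|\le C\e\int\omega e(w)+C_{\omega,\e}\mathcal R(w).
\end{equation}
The constants $C$ and $\delta$ are independent of $\omega$.
\end{stmt}

\begin{pf}
Fix $x$, and let $I=[y_0-2t,y_0+2t]$ and $k_I=\prod_j\sup_I\rho_j$. Each factor of $k_I$ is at least a fixed multiple of $t$. By \eqref{factor}, $|k|\le Ck_I$ and $|\nabla k|\le Ck_I/t$ on $I$. Moreover $|k|\approx k_I$ at those points of $I$ where $d$ is at least a fixed multiple of $t$. Hence $\int_{I'}|k|\approx tk_I$ for every subinterval $I'$ of length at least $t$. Define
\[
\langle w\rangle(x,y_0,t)=\int\chi\Big(\frac{y-y_0}t\Big)k^2w\,dy\ \Big/\int\chi\Big(\frac{y-y_0}t\Big)k^2\,dy .
\]
The kernel has integral one, and is at most $C|k|/\int_I|k|\le C/t$. Its derivatives in $x,y_0,t$ are $O(t^{-2})$ and have integral zero. Let $\M$ and $\M_k$ be the uncentered maximal operators in $y$ for the measures $dy$ and $|k|dy$. On the line, each is bounded on $L^2$ of its measure with an absolute constant. At every point $y\in I$ we now have $|\langle u\rangle|\le C\M u$ and $|\langle u\rangle|\le C\M_ku$, as well as
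\begin{equation}\label{mean}
t^{-1}|w-\langle w\rangle|+|\nabla_{y_0,t}\langle w\rangle|+|\p_x\langle w\rangle-\langle w_x\rangle|\le C\M w_y .
\end{equation}

Put $\overline u(x,y)=\langle u\rangle(x,y,\Lambda d(x,y))$, with $\Lambda\geq2$. Consider the sets
\[
Y_{in}=\{2^{-n-1}<d=|y-\gamma_i|\le2^{-n}\},\qquad Y_{in}'=\{\Lambda2^{-n-2}<|y-\gamma_i|\le\Lambda2^{-n-1}\}.
\]
For $y\in Y_{in}$ the averaging interval contains $Y'_{in}$, so $|\overline u|\le C\inf_{Y'_{in}}\M_ku$. Also $\int_{Y_{in}}|k|\le C\Lambda^{-1}\int_{Y'_{in}}|k|$, and for fixed $i$ the $Y'_{in}$ are disjoint. Summing, we get
\[
\int_{-r}^r|k|\overline u^2dy\le C\Lambda^{-1}\int|k|u^2dy\le\tfrac14\int|k|u^2dy
\]
for a suitable fixed $\Lambda$. We choose $r$ so small that all intervals used lie in the neighborhood where \eqref{factor} holds.

The function $\varphi=(\operatorname{sgn}k)(w-\overline w)$ tends to zero at the graphs, so by \eqref{mean} it is Lipschitz. It satisfies
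\[
|\varphi|\le C\M w,\qquad|\varphi_y|+|\varphi_x-(\operatorname{sgn}k)(w_x-\overline{w_x})|\le C\M w_y .
\]
Integrating $\omega\varphi Pw$ by parts gives
\begin{equation}\label{test}
\Big|\int\omega(w_y\varphi_y+kw_x\varphi_x)\Big|\le C_\omega\mathcal R(w).
\end{equation}
Therefore $\frac12\int\omega|k|w_x^2\le C\int\omega(|w_y|+|kw_x|)\M w_y+C_\omega\mathcal R(w)$, which implies \eqref{energy}.

For \eqref{equi} it suffices to treat one term $\lambda((y-\gamma)/x^q)$ on the side $x>0$. For $1\le j\le1/\e$ put
\[
t=2^jx^q,\qquad\chi_j=\chi((y-\gamma)/t),\qquad I_j=\{|y-\gamma|\le2t\},\qquad Y_j=\{t<|y-\gamma|\le2t\}.
\]
Use \eqref{test} with $\varphi=\chi_j(w-\langle w\rangle(x,\gamma,t))$, extended by zero to $x\le0$. Since $|t'|\le C_\e$, \eqref{mean} gives
\[
|\varphi_y-\chi_jw_y|\le C1_{Y_j}\M w_y,\qquad|\varphi_x-\chi_j(w_x-\langle w_x\rangle)|\le C_\e1_{I_j}\M w_y .
\]
Furthermore,
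\[
\int\chi_j|kw_x\langle w_x\rangle|\,dy\le C\Big(\int_{I_j}|kw_x|\Big)^2\Big/\int_{I_j}|k|\le C\int_{Y_j}|k|(\M_kw_x)^2dy .
\]
Sum over $j$ and multiply by $\e$. The $Y_j$ are disjoint, so the errors supported on them total at most $C\e\int\omega e(w)$. The remaining error is at most $C_\e\sup|k|^{1/2}\int\omega e(w)$, the supremum being taken over $|x|\le\delta$, $|y|\le C_\e\delta$. For small $\delta$ this gives \eqref{equi}.
\end{pf}

From now on let $\alpha=\tau^{-1}\sinh\tau x$ and $\omega=\alpha'=\cosh\tau x$, with $\tau\geq1$. Then $|\alpha|\le\omega/\tau$ and $0<\alpha/x\le\omega$.

\begin{stmt}{Lemma 3.3}
For each $\e$, all $\tau\geq\tau(\e)$, and $w\in C_c^\infty(X)$,
\[
\int\alpha k_xw_x^2\le C\e\int\omega e(w)+C_\e\tau^{-2}\int\omega(Pw)^2+C_{\e,\tau}\mathcal R(w).
\]
\end{stmt}

\begin{pf}
Choose $\eta>0$ with $C_\e\eta^{1/2}\le\e$, where $C_\e$ is the constant in \eqref{crude}, and put $\beta^*=\beta\chi(k/\eta)$. Then $\beta^*$ satisfies \eqref{crude} with a larger constant. After decreasing $\delta$ it also satisfies \eqref{fine}. Indeed, where $|k|\geq\eta$ and $|x|<\delta$, we have $\nu=0$ and the terms with a factor $x$ or $\beta$ are negligible, so that $|\beta_y|\le C\e$ there by \eqref{fine}.

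Let $B=(\alpha/x)\beta^*$ and $\omega_1=(\alpha/x)\chi(2x/\delta)$. For $|x|\geq\delta/2$ we have $\alpha/x\le2\omega/(\tau\delta)$. Hence for large $\tau$, throughout $X$,
\[
|\alpha k_x+(Bk)_y-\omega_1\nu k|\le C\e\omega|k|,\qquad B_y\geq-C\e\omega,\qquad|B|\le C_\e\omega/\tau .
\]
Also $|B_x||k|^{1/2}\le C\e\omega$. For the term in which $\chi(k/\eta)$ is differentiated this follows from $|\alpha|\le\omega/\tau$, and for the others from the choice of $\eta$. By \eqref{C},
\[
\int\alpha k_xw_x^2=\int(\alpha k_x+(Bk)_y)w_x^2-B_yw_y^2-2B_xkw_xw_y-2Bw_yPw .
\]
Since $\nu\geq0$, we have $\int\omega_1\nu kw_x^2\le\int\omega_1\nu(w_y^2+kw_x^2)$. The lemma now follows from \eqref{equi} and Cauchy's inequality.
\end{pf}

\begin{pf}[Proof of Theorem 3.1 in case $(iii)$]
Here $|b|\le C|k|$. Constants $C$ may again depend on $s$, but not on $\e$ or $\tau$. Put $\mathcal E=\int\omega(e(w)+e(\tw))$. Up to a bounded operator, $[P,T]$ equals $Rk_x\p_x$ with $R$ a multiplier of order $0$. So \eqref{D}, \eqref{comm} and Lemma 3.1 give
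\[
\mathcal P:=\int\omega\big((Pw)^2+(P\tw)^2\big)\le C\int\omega k_y^2w_x^2+C\mathcal E+C_\tau\N^2 .
\]
Taking $B=\omega k_y$ in \eqref{C} gives $\int\omega k_y^2w_x^2\le C\tau\mathcal E+C(\mathcal{PE})^{1/2}$. Therefore
\[
\mathcal P\le C\tau\mathcal E+C_\tau\N^2,\qquad\mathcal R(w)+\mathcal R(\tw)\le C_\tau(\mathcal E^{1/2}\N+\N^2).
\]
Next, $\|w_y\|_{(-1)}^2\le\|w_{yy}\|_{(-2)}\|w\|\le C\N^2$, so \eqref{comm} yields $\int\omega\tw_y^2\le2\int\omega w_y^2+C_\tau\N^2$. Applying \eqref{energy} to $w$ and $\tw$, we find
\[
\mathcal E\le C\int\omega w_y^2+C_\tau(\mathcal E^{1/2}\N+\N^2).
\]
On the other hand, by \eqref{A} and Lemma 3.3,
\begin{align*}
\int\omega w_y^2&\le(\sigma-\tfrac12)\int\alpha k_xw_x^2+(s-\sigma)\int\alpha k_x\tw_x^2+C\tau^{-1}\mathcal E+C_\tau\N^2\\
&\le C(\e+C_\e\tau^{-1})\mathcal E+C_{\e,\tau}(\mathcal E^{1/2}\N+\N^2).
\end{align*}
Choose $\e$ small and then $\tau$ large. This gives $\mathcal E\le C\N^2$, and \eqref{goal} follows because $d^m\le C|k|$.
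\end{pf}

\section{Linear Existence Theory and the Moser Estimate}

For even $\sigma\geq2$ let $X_\sigma=\{|x|<r(\frac14+\frac1{2\sigma}),\ |y|<r_1\}$, and let $X_\infty=\{|x|<r/4,\ |y|<r_1\}$.

\begin{stmt}{Proposition 4.1}
There is $r_1>0$ with the following property. If $2\le\sigma<s\le A\sigma$, if $L^*$ satisfies \eqref{coef}, and if $\theta\geq C$, then
\begin{equation}\label{dual}
\|Sv\|\le C\|SL^*v\|_{(1)}\qquad\text{for }v\in C_c^\infty(X_{\sigma+2}).
\end{equation}
Here $C$ depends on $s$, the constant in \eqref{coef}, and the $C^{l_0+\sigma+4}$ norms of the coefficients of $L^*$.
\end{stmt}

\begin{pf}
Let $v\in C_c^\infty(X_2)$, $w=Sv$ and $\hL=SL^*S^{-1}$. Take cutoffs $\psi_0(x),\psi_1(x)$ supported in $|x|<3r/4$, with $\psi_0=1$ near $[-r/2,r/2]$ and $\psi_1=1$ near $\operatorname{supp}\psi_0$. Then $w=S\psi_0S^{-1}(\psi_1w)$, and by \eqref{leib} the operator $S\psi_0S^{-1}$ has order $0$ uniformly in $\theta$. So the norms of $w$ are bounded by those of $\psi_1w$. Moreover, away from $\operatorname{supp}\psi_0$ each $x$-derivative of $w$ is $O(\|w\|)$ in $L^2$. By Lemma 2.2 and pseudolocality, $\|[\hL,\psi_1]w\|_{(1)}\le C\|w\|$. Theorem 3.1, applied to $\psi_1w$, now gives
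\begin{equation}\label{cpt}
\|w_y\|+\|w\|_{(1/(m+2))}\le C(\|SL^*v\|_{(1)}+\|w\|),
\end{equation}
with $C$ independent of $r_1$.

To remove the last term we prove by induction that
\begin{equation}\label{inj}
\|v\|_{(-\sigma-4)}\le C\|L^*v\|_{(-\sigma-3)}\qquad\text{for }v\in C_c^\infty(X_\sigma).
\end{equation}
For $\sigma=2$, use \eqref{cpt} with $s=6$ and $\theta=1$. Its constant is then uniform in $\zeta$. Since $\|w\|\le2r_1\|w_y\|$, the last term is absorbed if $r_1$ is small. This fixes $r_1$.

Assume \eqref{inj}. Let $v\in C_c^\infty(X_{\sigma+2})$ and $J=(1-\theta^{-2}\p_x^2)^{-(s-\sigma)/2}$, so that $\|Jv\|_{(-\sigma)}=\|w\|$. Expand $JL^*J^{-1}-L^*$ as in \eqref{leib}. In the $j$th term, $j\geq1$, the multiplier has norm $O(\theta^{-j})$, while the coefficients are $O(\theta^{j-1})$ in $C^\sigma$. Hence
\[
\|L^*Jv-JL^*v\|_{(-\sigma-3)}\le C\theta^{-1}\|w\| .
\]
Away from the diagonal, the kernel of $J$ and all its derivatives are exponentially small in $\theta$. Also $\|v\|_{(-s)}\le\|w\|$. We may therefore cut $Jv$ off to $X_\sigma$ at the cost of $C\theta^{-1}\|w\|$, and \eqref{inj} yields
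\[
\|w\|_{(-4)}\le C\|SL^*v\|+C\theta^{-1}\|w\| .
\]
Combine this with \eqref{cpt} and the inequality $\|w\|\le\eta\|w\|_{(1/(m+2))}+C_\eta\|w\|_{(-4)}$. For small $\eta$ and large $\theta$ we get \eqref{dual}. Finally, \eqref{dual} with $s=\sigma+6$ and one fixed large $\theta$ is \eqref{inj} for $\sigma+2$.
\end{pf}

We now return to the coordinates $(x_1,x_2)$.

\begin{stmt}{Theorem 4.1}
Given $A\geq4$, there are $\e_1>0$ and a disc $D$ about the origin with the following property. Let $4\le\sigma<s\le A\sigma$ be even, let $\|\zeta\|_l\le\e_1$, and let $g\in C_c^\infty(D)$. Then some $w\in H^{s-1}(\R^2)$ solves $\mathcal L_{z_0+\zeta}w=g$ in $D$ and satisfies
\[
\|w\|\le C\|g\|_\sigma,\qquad\|w\|_{s-1}\le C\big(\|g\|_s+(1+\|\zeta\|_{s+l})\|g\|_\sigma\big).
\]
The constant depends only on $s$ and on an upper bound for $\|\zeta\|_{\sigma+l}$.
\end{stmt}

\begin{pf}
Choose $D$ so that the disc of twice its radius is mapped into $X_\infty$ for every $\zeta$. For $g\neq0$ define $\theta$ by
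\[
\theta^{s-\sigma}=C_2+\|\zeta\|_{s+l}+\|g\|_s/\|g\|_\sigma,
\]
with $C_2$ large. By interpolation, for $j\le s$,
\[
\|\zeta\|_{l+j}\le C\theta^{(j-\sigma)_+},\qquad\|g\|_j\le C\theta^{(j-\sigma)_+}\|g\|_\sigma,
\]
where $C$ is independent of $C_2$. The function $j\mapsto(j-\sigma)_+$ is superadditive. By the chain rule and Gronwall's inequality, bounds of this form therefore pass to products, compositions, flows and inverse maps. So the coordinate change, its inverse, $E^{\pm1}$, and the coefficients of $L$ and $L^*$ satisfy bounds of the form \eqref{coef}. Likewise $g_1=g/(EH_{11})$, as a function of $(x,y)$, satisfies the same bounds as $g$. In particular $\|S^{-1}g_1\|\le C\|g\|_\sigma$.

By \eqref{dual}, $|(g_1,v)|\le C\|g\|_\sigma\|SL^*v\|_{(1)}$ for $v\in C_c^\infty(X_\infty)$. The Hahn-Banach theorem gives $u$ with $Lu=g_1$ in $X_\infty$ and $\|S^{-1}u\|_{(-1)}\le C\|g\|_\sigma$. Hence
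\[
\|\p_x^ju\|\le C\theta^{(j+1-\sigma)_+}\|g\|_\sigma,\qquad j\le s-1 .
\]
The same bound holds in $X_\infty$ for every derivative of order $j$. This follows by induction on the number of $y$-derivatives from
\[
u_{yy}=g_1-(ku_x)_x-bu_x-cu .
\]
For a single $y$-derivative one uses that the $H^2$ norm of a function $U$ on a rectangle is controlled by the $L^2$ norms of $U,U_{xx},U_{yy}$. Let $w$ be $Eu$ in the original coordinates, cut off outside $D$. The cases $j=0$ and $j=s-1$ are the desired estimates.
\end{pf}

\section{The Nash-Moser Procedure}

The solution in Theorem 4.1 depends on $s$. We therefore let $s$ increase slowly during the iteration.

Put $\gamma=2l+12$ and $A=2(\gamma+20)$, and let $\sigma(s)$ be the least even integer $\geq s/A$. Fix an even $s_0$ so large that for $s\geq s_0$
\begin{equation}\label{window}
\sigma(s)\geq4,\qquad(\sigma(s)+l+2)(\gamma+20)\le s-1 .
\end{equation}
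Let $D_\delta$ be the disc of radius $\delta$, with $D_{2\delta}\subset D$. By rescaling, there is an extension operator from $C^\infty(\overline D_\delta)$ to $C_c^\infty(D_{2\delta})$ whose norm on $H^j$ is at most $C_j\delta^{-j}$. Set $t_0=\delta^{-s_0-1}$ and $t_{n+1}=t_n^{3/2}$. Let $\Pi_n$ be the Fourier truncation to $\langle\xi\rangle\le t_n$ in $\R^2$.

Start with $\zeta_0=0$. Given $\zeta_n$, put $z_n=z_0+\zeta_n$ and let $g_n$ be the extension of $-\Phi(z_n)|_{D_\delta}$. Let $w_n$ be the solution of $\mathcal L_{z_n}w_n=g_n$ given by Theorem 4.1 with $s=s_n$ and $\sigma=\sigma(s_n)$. Put $\zeta_{n+1}=\zeta_n+\Pi_nw_n$. The orders $s_{n+1}\in\{s_n,s_n+2\}$ will be chosen below. We prove by induction
\[
\mathrm I_n:\ \|\Phi(z_n)\|_{L^2(D_\delta)}\le t_n^{-20},\qquad\qquad\mathrm{II}_n:\ \|\zeta_n\|_{s_n+l}\le t_n^\gamma .
\]

\begin{stmt}{Proposition 5.1}
Suppose that $\mathrm I_n$ and $\mathrm{II}_n$ hold and that $\|\zeta_n\|_l\le\e_1/2$. Suppose also that $t_n\geq C\delta^{-s_n}$, for a suitable $C$ depending only on $s_n$ and a bound for $\|\zeta_n\|_{\sigma(s_n)+l}$. Then $\mathrm I_{n+1}$ and $\mathrm{II}_{n+1}$ hold for either choice of $s_{n+1}$, and
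\begin{equation}\label{incr}
\|w_n\|_{\sigma(s_n)+l+2}\le t_n^{-16}.
\end{equation}
\end{stmt}

\begin{pf}
Write $t,s,\sigma$ for the values at step $n$. Each constant is absorbed by one power of $t$. By $\mathrm I_n$, $\mathrm{II}_n$ and Moser's composition inequality, $\|g_n\|\le t^{-19}$ and $\|g_n\|_s\le t^{\gamma+1}$. Interpolation and \eqref{window} give $\|g_n\|_\sigma\le t^{-18}$. By Theorem 4.1,
\[
\|w_n\|\le t^{-17},\qquad\|w_n\|_{s-1}\le t^{\gamma+2},
\]
and a second interpolation gives \eqref{incr}. The spectrum of $\zeta_{n+1}$ lies in $\langle\xi\rangle\le t$, so
\[
\|\zeta_{n+1}\|_{s+2+l}\le t^{l+3}\|\zeta_{n+1}\|_{s-1}\le2t^{\gamma+l+5}\le t^{3\gamma/2}.
\]
This is $\mathrm{II}_{n+1}$. In $D_\delta$ we have
\[
\Phi(z_{n+1})=\mathcal L_{z_n}(\Pi_n-1)w_n+(\Phi'(z_n)-\mathcal L_{z_n})\Pi_nw_n+Q_n,
\]
where $Q_n$ is the quadratic Taylor remainder. In view of \eqref{Lz}, the $L^2$ norm of the right side is at most
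\[
C\big(t^{3-s}\|w_n\|_{s-1}+\|g_n\|_1\|w_n\|_l+\|w_n\|_l^2\big)\le Ct^{-32}\le t_{n+1}^{-20}.
\]
This is $\mathrm I_{n+1}$.
\end{pf}

\begin{pf}[Proof of Theorem 1.3]
Since $\Phi(z_0)$ vanishes to infinite order, $\mathrm I_0$ holds for small $\delta$, and $\mathrm{II}_0$ is trivial. We may also assume $\sum t_n^{-16}\le\e_1/2\le1$. If $\delta$ is small, Proposition 5.1 then applies for as long as $s_n=s_0$.

Suppose that the order $s$ is first used at step $n'$. As $\sigma(s+2)\le\sigma(s)+2$, \eqref{incr} shows that at all later steps
\[
\|\zeta_n\|_{\sigma(s+2)+l}\le\|\zeta_{n'}\|_{\sigma(s)+l+2}+1 .
\]
So the lower bound on $t_n$ required for the order $s+2$ is already known at step $n'$. We keep $s_n=s$ until $t_n$ exceeds that bound, and then pass to $s+2$. Thus the induction continues indefinitely, and $s_n\to\infty$. By \eqref{incr}, $\zeta_n$ converges in every $H^j(\R^2)$. The limit $\zeta$ is smooth, and $\Phi(z_0+\zeta)=0$ in $D_\delta$ by $\mathrm I_n$. Finally, $\|\zeta\|_l\to0$ as $\delta\to0$.
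\end{pf}

\section{Nonsolvability}

We begin with a version for weak solutions of the cap estimate in [18].

\begin{stmt}{Lemma 6.1}
Let $n\geq2$ and $L=P+(nk_x+\tilde bk)\p_x+c$, with $k,\tilde b,c\in C^{l_0+3}(\overline X)$. Suppose that $k>0$ on $\p X$, and that $k_x<0$ wherever $k=k_y=0$ and $x\le x_*$. Let $x_{**}>x_*$. If $u$ and $Lu$ are in $L^2_{\rm loc}(X\cap\{x<x_{**}\})$, then $u\in H^1_{\rm loc}(X\cap\{x<x_*\})$. The corresponding local estimates are uniform under small $C^{l_0+3}$ perturbations of the coefficients.
\end{stmt}

\begin{pf}
Near $\p X$ the operator is elliptic, so $u\in H^2_{\rm loc}$ there. Cut $u$ off near $\p X$, and also by a function of $x$ between $x_*$ and $x_{**}$. Then $u$ has compact support, $Lu\in H^{(-1)}$, and $Lu\in L^2$ in a neighborhood of $\{x\le x_*\}$.

Use \S2 with $\sigma=0$, $s=2$. Let $w=\psi_1Su$, where $\psi_1(x)$ is a cutoff equal to $1$ near $\operatorname{supp}u$. By the equation $w\in H^2$, so Lemma 2.3 applies to $w$ by density. By pseudolocality, $\|w\|$ and $\|\hL w\|_{L^2(x<x_*)}$ are bounded uniformly in $\theta$. We absorb these norms in the constants $C_\tau$ below.

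Let $\alpha=\exp(-\tau/(x_*-x))$ for $x<x_*$, and $\alpha=0$ otherwise. Put $\omega=-\alpha'$, so that $\alpha\le C\omega/\tau$. Choose $\Lambda$ so that $a^2:=-k_x+\Lambda(k_y^2+k^2)$ is positive on $\overline X\cap\{x\le x_*\}$. In \eqref{A} the terms containing $k_x$ are $\alpha k_x((n+\frac12)w_x^2-2\tw_x^2)$. By \eqref{comm}, $\|\alpha^{1/2}a\tw_x\|\le\|\alpha^{1/2}aw_x\|+C_\tau$. Since $n+\frac12>2$, Cauchy's inequality gives
\begin{equation}\label{cap}
\int\omega w_y^2+\alpha w_x^2\le C\int\alpha(k_y^2+k^2)w_x^2+C_\tau,
\end{equation}
with $C$ independent of $\tau$. Let $\chi_\eta=\chi(k/\eta)$. From \eqref{B},
\[
\int\alpha k^2w_x^2\le C\int\alpha w_y^2+C_\tau,\qquad\int\omega\chi_\eta^2k^2w_x^2\le2\eta\int\omega w_y^2+C_{\eta,\tau}.
\]
Now take $B=\alpha\chi_\eta k_y$ in \eqref{C}, and use \eqref{B} to replace $B_ykw_x^2$ by $-B_yw_y^2$. We have $|B_x|\le C\omega\chi_\eta+C_\eta\alpha$ and $1-\chi_\eta\le C_\eta k^2$. With \eqref{D} we obtain
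\[
\int\alpha(k_y^2+k^2)w_x^2\le C\eta^{1/2}\int\omega w_y^2+C_\eta\|\alpha^{1/2}w_y\|\,\|\alpha^{1/2}\nabla w\|+C_{\eta,\tau}.
\]
Insert this in \eqref{cap}, and choose $\eta$ small and then $\tau$ large. It follows that $\int\alpha|\nabla w|^2$ is bounded independently of $\theta$. Let $\theta\to\infty$.
\end{pf}

Put $N_0=l_0+10$. We describe the data of Theorem 1.4 by one smooth function $\phi$. In case $(a)$ write $K=-\Delta\phi$. In case $(b)$ use isothermal coordinates, so that $h=e^{2\phi}(dx_1^2+dx_2^2)$ and $K=-e^{-2\phi}\Delta\phi$, and consider \eqref{darboux}. Both equations are geometric; the part of Lemma 2.1 concerning geometric equations does not use $\Gamma_{ij}^k(0)=0$. An \textit{$M$-solution} on a disc $D$ is a solution with $|z|_{C^{N_0}(\overline D)}\le M$ along which $f\geq1/M$.

Where $H_{11}\neq0$, write the equation as
\begin{equation}\label{F}
z_{22}=F(x_1,x_2,z,\nabla z,z_{11},z_{12}),\qquad F_{z_{12}}=2\mu,\quad F_{z_{11}}=-\mu^2-\kappa .
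\end{equation}
Let $z\in C^{N_0}\cap H^n_{\rm loc}$ be a solution, with $n\geq N_0$, and put $u=\p_1^nz$. Differentiating \eqref{F} gives, in the sense of distributions,
\begin{equation}\label{diff}
H_{11}^{-1}\Phi'(z)u+n(\p_1\kappa)\p_1u-2n(\p_1\mu)Yu=g_n .
\end{equation}
Here $g_n$ contains only derivatives of $z$ of order at most $n$. By the Gagliardo-Nirenberg inequalities, it is bounded in $L^2_{\rm loc}$ in terms of the data and the local $C^4$ and $H^n$ norms of $z$. The proof of Lemma 2.1 turns the left side of \eqref{diff} into an operator of the form in Lemma 6.1. Whenever that lemma applies it gives $\nabla\p_1^nz\in L^2_{\rm loc}$. The other derivatives of order $n+1$ are then recovered from \eqref{F}, so that $z\in H^{n+1}_{\rm loc}$, with estimates.

\begin{stmt}{Proposition 6.1}
Suppose that $K=|\nabla K|=0$ and $\Hess K\geq0$ at the center of a disc $D$, and let $M\geq1$. There are functions $\varphi\in C_c^\infty(D)$, arbitrarily small in $C^\infty$, such that the data $\phi+\varphi$ admit no $M$-solution on $D$.
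\end{stmt}

\begin{pf}
Translate the center to $0$. If the assertion is false, there is $N\geq N_0+5$ such that an $M$-solution exists whenever $|\varphi|_{C^{N-1}}<1/N$. All perturbations below stay in this open set. Subtracting from $\phi$ a small multiple of $(x_1^2+x_2^2)^2$ times a cutoff, we may assume $\Hess K(0)>0$.

\textit{Step 1: a region of negative curvature.} For data near $\phi$, the values $|H(0)|$ of all $M$-solutions have a positive lower bound. Otherwise a limit would be a $C^3$ solution for $\phi$ with $H(0)=0$. The linear part of $H$ would then have positive determinant away from $0$. Its trace would be a linear function on $\R^2$ vanishing only at $0$, which is impossible.

After a rotation, $|H_{11}|$ is therefore bounded below near $0$. The coordinates $(x,y)$ of any such solution exist, with uniform bounds, on a square $X$ of fixed size. If $X$ is small, then in all these coordinates the function $K$ of any data sufficiently near $\phi$ is convex on $\overline X$ and positive on $\p X$. Fix such data $\phi_*$ with $K_*(0)<0$, by adding to $\phi$ a small function whose Laplacian is positive at $0$. By convexity,
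\begin{equation}\label{tips}
x\,\p_xK_*\geq-K_*(0)>0\qquad\text{wherever }K_*=\p_yK_*=0 .
\end{equation}

\textit{Step 2: regularity on both sides.} Fix a radial function $0\not\equiv\Psi\in C_c^\infty(\R^2)$. For large $\lambda$, let $z^\lambda$ be an $M$-solution for the data $\phi_*+\lambda^{-N}\Psi(\lambda x_1,\lambda x_2)$. Pass to a sequence $\lambda\to\infty$ along which $z^\lambda$ converges in $C^{N_0-1}$. Then one rotation serves for all terms, and for each $n$ the coefficients obtained from \eqref{diff} converge in $C^{l_0+3}$. The perturbation does not change $K_*$ near its zero set. By \eqref{tips}, Lemma 6.1 applies for every $x_*$ below a small positive number. It also applies after the reflection $x\mapsto-x$.

Induction on $n$ gives two conclusions. First, each $z^\lambda$ is smooth on $X$. Second, on each compact subset of $X\setminus\{x=0\}$ every derivative of $z^\lambda$ with respect to $(x_1,x_2)$ is bounded as $\lambda\to\infty$, because there the data are eventually independent of $\lambda$.

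\textit{Step 3: crossing the perturbation.} We drop the superscript $\lambda$. Near $0$ we have $\kappa<0$, and the characteristic fields are $Y_\pm=Y\pm\sqrt{-\kappa}\,\p_1$. Both are transversal to the lines $x=\text{const}$, with slopes $|dy/dx|\le\Lambda/2$ for a fixed $\Lambda$. For small $\varrho$ let
\[
\mathcal T=\{|x|\le\varrho,\ |y|\le\Lambda(2\varrho-x)\}.
\]
From any point of $\mathcal T$, both characteristics run back to $x=-\varrho$ inside $\mathcal T$. Let $1_\lambda$ be the indicator of the support of the perturbation. Its integral along a characteristic is $O(1/\lambda)$. The derivatives of the perturbed $\phi$ are bounded up to order $N$. Those of order $N+1$ are $O(1+\lambda1_\lambda)$, and those of order $N+2$ are $O(1+\lambda^21_\lambda)$.

Let $5\le n\le N+1$, and suppose that the derivatives of $z$ of order less than $n$ are bounded on $\mathcal T$. Put $U_\pm=Y_\mp\p_1^{n-1}z$. Differentiating \eqref{F} $n-2$ and $n-1$ times gives
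\begin{align}
|\nabla^nz|&\le C(|U_+|+|U_-|)+C_\varrho(1+|\nabla^{n-2}K|),\nonumber\\
\big|Y_\pm U_\pm-fH_{11}^{-1}\p_1^{n-1}K\big|&\le C(|U_+|+|U_-|)+C_\varrho(1+\lambda1_\lambda).\label{char}
\end{align}
The constant $C$ is independent of $\varrho$, since $\nabla^nz$ enters linearly with coefficients controlled by $|z|_{C^3}$. By Step 2, $U_\pm$ are bounded on the sides $x=\pm\varrho$. Gronwall's inequality and induction show that $\nabla^nz$ is bounded on $\mathcal T$ for $n\le N$. For $n=N+1$ they give $|U_\pm|\le C\lambda+C_\varrho$.

Take $n=N+1$, and integrate \eqref{char} from $x=-\varrho$ to $x=\varrho$ along the $Y_+$ characteristic through $(x_1,x_2)=(\xi/\lambda,0)$. Let $\p_2+v\p_1$ be the limit of $Y_+(0)$, and put $R(\xi)=\int\Psi(\xi+vt,t)\,dt$. Then
\[
\int(\p_1^N\Delta\Psi)(\xi+vt,t)\,dt=(1+v^2)R^{(N+2)}(\xi).
\]
So the integral of $fH_{11}^{-1}\p_1^NK$ equals $\lambda(c_1R^{(N+2)}(\xi)+o(1))$, with $c_1\neq0$ independent of $\varrho$. Since $U_+$ is bounded at both ends,
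\[
\lambda\,|c_1R^{(N+2)}(\xi)+o(1)|\le C\varrho\lambda+C_\varrho .
\]
Let $\lambda\to\infty$ and then $\varrho\to0$. We get $R^{(N+2)}\equiv0$, and hence $R\equiv0$, because $R$ has compact support. The Fourier transform of $\Psi$ then vanishes on a line through the origin. As $\Psi$ is radial, $\Psi\equiv0$, a contradiction.
\end{pf}

\begin{pf}[Proof of Theorem 1.4]
After passing to a subsequence, choose disjoint closed discs $\overline D_j$ centered at $p_j$ and not containing $0$. By Proposition 6.1 there are $\varphi_j\in C_c^\infty(D_j)$, with $|\varphi_j|_{C^j}\le2^{-j}$, such that $\phi+\varphi_j$ admits no $j$-solution on $D_j$. The function $\phi+\sum\varphi_j$ is smooth and has the same Taylor series at $0$ as $\phi$. For these data, a $C^{N_0}$ solution near $0$ with $f>0$ would be a $j$-solution on $D_j$ for all large $j$. So no such solution exists, which proves $(a)$. In case $(b)$ a $C^{N_0}$ isometric immersion would supply one, namely its component along the normal direction at $0$.
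\end{pf}

\section*{References}
{\small
\begin{enumerate}\setlength{\itemsep}{0pt}
\item Arnold, V. I., Gusein-Zade, S. M., Varchenko, A. N.: Singularities of Differentiable Maps, Vol. I. Birkh\"auser, Boston, 1985.
\item Beals, R.: Indefinite Sturm-Liouville problems and half-range completeness. J. Differential Equations \textbf{56}, 391--407 (1985).
\item Han, Q.: Local isometric embedding of surfaces with Gauss curvature changing sign stably across a curve. Calc. Var. PDE \textbf{25}, 79--103 (2006).
\item Han, Q., Hong, J.-X.: Isometric Embedding of Riemannian Manifolds in Euclidean Spaces. AMS, Providence, 2006.
\item Han, Q., Hong, J.-X., Lin, C.-S.: Local isometric embedding of surfaces with nonpositive Gaussian curvature. J. Differential Geom. \textbf{63}, 475--520 (2003).
\item Han, Q., Khuri, M.: On the local isometric embedding in $\R^3$ of surfaces with Gaussian curvature of mixed sign. Comm. Anal. Geom. \textbf{18}, 649--704 (2010).
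\item Han, Q., Khuri, M.: Smooth solutions to a class of mixed type Monge-Amp\`ere equations. arXiv:1204.6704.
\item Hong, J.-X., Zuily, C.: Existence of $C^\infty$ local solutions for the Monge-Amp\`ere equation. Invent. Math. \textbf{89}, 645--661 (1987).
\item Khuri, M.: Local solvability of a class of degenerate Monge-Amp\`ere equations and applications to geometry. arXiv:1003.2243.
\item Khuri, M.: The local isometric embedding in $\R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign to finite order on a curve. J. Differential Geom. \textbf{76}, 249--291 (2007).
\item Khuri, M.: Counterexamples to the local solvability of Monge-Amp\`ere equations in the plane. Comm. PDE \textbf{32}, 665--674 (2007).
\item Khuri, M.: Boundary value problems for mixed type equations and applications. arXiv:1106.4000.
\item Lin, C.-S.: The local isometric embedding in $\R^3$ of 2-dimensional Riemannian manifolds with nonnegative curvature. J. Differential Geom. \textbf{21}, 213--230 (1985).
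\item Lin, C.-S.: The local isometric embedding in $\R^3$ of two-dimensional Riemannian manifolds with Gaussian curvature changing sign cleanly. Comm. Pure Appl. Math. \textbf{39}, 867--887 (1986).
\item Lin, T.-Y.: On the local isometric embedding in $\R^3$ of surfaces with zero sets of Gaussian curvature forming cusp domains. arXiv:1510.07505.
\item Nadirashvili, N., Yuan, Y.: Counterexamples for local isometric embedding. arXiv:math/0208127.
\item Nakamura, G., Maeda, Y.: Local smooth isometric embeddings of low-dimensional Riemannian manifolds into Euclidean spaces. Trans. Amer. Math. Soc. \textbf{313}, 1--51 (1989).
\item OpenAI: A smooth metric with no local isometric immersion into three-space. Preprint, September 2026, github.com/openai/math.
\end{enumerate}}

\end{document}
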